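\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\C{\mathbb{C}} \def\R{\mathbb{R}} \def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}} \def\cP{\mathcal{P}}
\def\fg{\mathfrak{g}} \def\fk{\mathfrak{k}} \def\fp{\mathfrak{p}} \def\fa{\mathfrak{a}}
\def\sL{\mathsf{L}} \def\sQ{\mathsf{Q}} \def\sS{\mathsf{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
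\title{Superrigidity for von Neumann algebra valued representations and cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The superrigidity theorems of Margulis and Zimmer are extended to representations and bounded cocycles with values in the invertible group of an arbitrary finite von Neumann algebra. After conjugation by a log-square integrable operator, each one is the product of a finite dimensional representation and a commuting unitary part. In particular, its Lyapunov distributions have finite support.
\end{abstract}

\noindent
{\bf Keywords}: superrigidity, finite von Neumann algebras, Lyapunov exponents, harmonic maps\\
{\bf MSC}: 22E40, 37A20, 37H15, 46L10

\tableofcontents

\section{Introduction}

\subsection{Finite dimensional superrigidity}

Throughout, $G$ is the group of real points of a connected, simply connected, semisimple algebraic $\R$-group. We assume that each simple factor of its Lie algebra $\fg$ either has real rank at least two, or is $\mathfrak{sp}(m,1)$ with $m\ge2$, or is $\mathfrak f_4^{(-20)}$. The group $G$ is connected, and every finite dimensional representation of $\fg$ integrates to $G$. Call a lattice $\Gamma<G$ {\bf admissible} if it is cocompact, or if it is irreducible and $G$ has real rank at least two. The basic example is $\SL(m,\Z)<\SL(m,\R)$ with $m\ge3$.

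One form of Margulis' Superrigidity Theorem \cite{Ma,FM}, due to Corlette \cite{Co92} in rank one, says that every homomorphism $\pi:\Gamma\to\GL(d,\C)$ can be written as
\begin{equation}\label{eq:classical}
\pi(\gamma)=b\,\rho(\gamma)u(\gamma)\,b^{-1},
\end{equation}
where $\rho$ is a representation of $G$ and $u$ is a unitary representation of $\Gamma$ commuting with $\rho(G)$. Zimmer's Cocycle Superrigidity Theorem gives a similar decomposition of matrix valued cocycles over probability-measure-preserving actions of $G$ \cite{Zi,FM,CZ,FH}.

These theorems are closely tied to the Multiplicative Ergodic Theorem (MET). Margulis' first proof used the MET. Conversely, the decomposition shows that all Lyapunov exponents come from the weights of $\rho$.

\subsection{Previous literature}

Bowen, Hayes and Lin \cite{BHL} proved a MET for cocycles with values in a tracial von Neumann algebra $M$. There the exponents are replaced by a Lyapunov distribution, which can be continuous. It is natural to ask whether superrigidity survives in that setting, or whether continuous dimension gives a higher rank group room for new representations.

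Some cases without exponential growth are understood. Homomorphisms from higher rank lattices to the \emph{unitary} group of a finite von Neumann algebra were classified by Bekka \cite{Be} for $\SL(m,\Z)$, and by Peterson \cite{Pe} and Boutonnet--Houdayer \cite{BH} more generally. Uniformly bounded groups in a finite von Neumann algebra are similar to unitary groups \cite{VZ}.

There are also superrigidity theorems for infinite dimensional spaces of non-positive curvature. Monod \cite{Mo} treats lattices in products, assuming that the action does not escape to infinity. Duchesne \cite{Du} treats symmetric spaces of finite rank. Fisher--Hitchman \cite{FH} treat spaces of $\rL^2$-maps into a finite dimensional symmetric space. None of these covers a general representation in a II$_1$ factor, where the associated symmetric space has infinite rank and there are no algebraic hulls.

\subsection{von Neumann algebras}\label{sec:vna}

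We will prove (\ref{eq:classical}) with the matrix algebra replaced by any von Neumann algebra $M$ with a faithful normal tracial state $\tau$. Write $\|\cdot\|_\infty$ for the operator norm, $\|x\|_p=\tau(|x|^p)^{1/p}$ and $\ip{x,y}=\tau(x^*y)$. Let $M^\times$ be the group of invertible elements of $M$, and let $\rL^0(M,\tau)$ be the algebra of affiliated operators. In the topology of convergence in measure, $\rL^0(M,\tau)$ is a topological $*$-algebra, and $x\mapsto\phi(x)$ is continuous on self-adjoint elements for every continuous $\phi:\R\to\R$ \cite[\S5.2]{BHL}.

Following \cite{BHL}, set
$$\GL^2(M,\tau)=\{b\in\rL^0(M,\tau)^\times:\ \ell(b)<\infty\},\qquad \ell(b)=\|\log|b|\|_2.$$
By \cite[Theorems 1.2 and 4.1]{BHL}, which build on \cite{AL}, this is a group acting isometrically on its positive cone $\cP$. It follows that $\ell(b^{-1})=\ell(b)$ and $\ell(bb')\le\ell(b)+\ell(b')$.

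Fix a maximal compact subgroup $K<G$, with Cartan decomposition $\fg=\fk\oplus\fp$. Let $|g|$ be the distance from $K$ to $gK$ in $G/K$.

\begin{defn}
An {\bf algebraic representation} of $G$ in $M$ is a continuous homomorphism $\rho:G\to M^\times$, with image in a finite dimensional $*$-subalgebra, such that $\rho(K)$ consists of unitaries and $\rho(\exp\fp)$ consists of positive operators.
\end{defn}

\subsection{Example: group von Neumann algebras}

Let $\Gamma=\SL(3,\Z)$, let $\lambda$ be its regular representation, and let $L(\Gamma)=\lambda(\Gamma)''$. Then
$$\pi(\gamma)=\gamma\otimes\lambda(\gamma)\in \mathrm M_3(\C)\otimes L(\Gamma)$$
is a representation in a II$_1$ factor. It grows exponentially and is not a sum of finite dimensional representations. The results below say that tensor products of this kind account for everything.

\subsection{Main results}

\subsubsection{Representations of lattices}

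\begin{thm}\label{thm:main}
Let $\Gamma<G$ be an admissible lattice, let $(M,\tau)$ be a finite von Neumann algebra, and let $\pi:\Gamma\to M^\times$ be any homomorphism. Then there are an algebraic representation $\rho$ of $G$ in $M$, a unitary representation $u$ of $\Gamma$ in $\rho(G)'\cap M$, and $b\in\GL^2(M,\tau)$ such that
$$\pi(\gamma)=b\,\rho(\gamma)u(\gamma)\,b^{-1}\qquad\forall\gamma\in\Gamma.$$
Moreover, $\ell(b)$ is bounded in terms of $\Gamma$ and the norms of $\pi$ on a finite symmetric generating set. The bound does not depend on $(M,\tau)$.
\end{thm}

\begin{remark}
Both $\pi$ and $\rho u$ consist of bounded operators, but $b$ cannot always be chosen in $M^\times$. See \S\ref{sec:counter}.
\end{remark}

The unitary part can be identified using \cite{Pe,BH}. This gives a complete classification.

\begin{thm}\label{thm:class}
Suppose in addition that $\fg$ is simple of real rank at least two, and that $\Gamma$ meets the center of $G$ trivially. Then $b^{-1}\pi b$ is the image of a countable direct sum $\bigoplus_j\rho_j\otimes u_j$ under a unital normal embedding $\bigoplus_j\End(V_j)\otimes N_j\to M$. Here $(\rho_j,V_j)$ is an irreducible finite dimensional representation of $G$, and for each $j$ either
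\begin{itemize}
\item $N_j$ is a matrix algebra and $u_j$ is an irreducible unitary representation of $\Gamma$, or
\item $N_j=L(\Gamma)$ and $u_j$ is the regular representation.
\end{itemize}
\end{thm}

\subsubsection{Cocycles}

\begin{thm}\label{thm:cocycle}
Let $G$ act ergodically on a standard probability space $(X,\mu)$, preserving $\mu$. Let $(M,\tau)$ be a finite von Neumann algebra with separable predual. Let $c:G\times X\to M^\times$ be Borel for the strong operator topology and satisfy
$$c(gg',x)=c(g,g'x)c(g',x).$$
Assume $\|c(g,x)\|_\infty\le L$ whenever $|g|\le1$. Then there are an algebraic representation $\rho$ of $G$ in $M$, a cocycle $u$ with values in the unitary group of $\rho(G)'\cap M$, and a measurable map $b:X\to\GL^2(M,\tau)$ such that, for every $g$ and a.e.\ $x$,
$$c(g,x)=b(gx)\,\rho(g)u(g,x)\,b(x)^{-1}.$$
Moreover, $\int\ell(b(x))^2\,d\mu(x)$ is bounded in terms of $G$ and $L$.
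\end{thm}

This is a case of Theorem \ref{thm:general}, in which the base of the cocycle may be non-commutative.

\subsubsection{The Lyapunov distribution}

For $g\in G$, let $e_z$ be the spectral idempotent of $\rho(g)$ at an eigenvalue $z$. Set $\nu_g=\sum_z\tau(e_z)\delta_{\log|z|}$.

\begin{thm}\label{thm:lyap}
In the setting of Theorem \ref{thm:cocycle}, for every $g\in G$ and a.e.\ $x$, the spectral measure of $m^{-1}\log|c(g^m,x)|$ converges weakly to $\nu_g$ as $m\to\infty$.
\end{thm}

So the Lyapunov distribution of \cite{BHL} has finite support for every element of $G$. The number of atoms is at most the number of weights of $\rho$.

\subsubsection{Almost representations}

Theorem \ref{thm:main} applies to ultraproducts of matrix algebras. Therefore (\ref{eq:classical}) is stable under small errors, uniformly in the dimension. In the next statement matrices carry the normalized trace.

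\begin{thm}\label{thm:almost}
Let $\Gamma=\ip{\Sigma\mid\mathcal R}$ be a finite presentation of an admissible lattice, let $F$ be the free group on $\Sigma$, and let $L\ge1$. There is a constant $C$ such that for each $\delta>0$ there is $\delta'>0$ with the following property. Let $d$ be arbitrary, and let $\pi:F\to\GL(d,\C)$ be a homomorphism with
$$\|\pi(s)^{\pm1}\|_\infty\le L\quad(s\in\Sigma),\qquad\|\pi(r)-1\|_2<\delta'\quad(r\in\mathcal R).$$
Then there are $b\in\GL(d,\C)$ with $\ell(b)\le C$, an algebraic representation $\rho$ of $G$ on $\C^d$, and a homomorphism $u:F\to U(d)$ commuting with $\rho(G)$, such that
\begin{itemize}
\item $\|u(r)-1\|_2<\delta$ for all $r\in\mathcal R$;
\item for each $s\in\Sigma$, at most $\delta d$ singular values of $b^{-1}\pi(s)b-\rho(s)u(s)$ exceed $\delta$.
\end{itemize}
\end{thm}

\subsubsection{Remarks on the hypotheses}

The hypotheses on $G$ cannot simply be dropped, since any lattice that maps onto $\Z$ has non-unitary characters. Admissibility is used only to know that word length in $\Gamma$ is at most $C|\gamma|+C$. Boundedness in operator norm is used throughout, and we do not prove the following extension.

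\begin{conj}
The decomposition in Theorem \ref{thm:main} holds for every homomorphism $\pi:\Gamma\to\GL^2(M,\tau)$, if $\rho$ is allowed to be a countable direct sum of algebraic representations.
\end{conj}

\subsection{Proof overview}

A cocycle defines an isometric action of $G$ on $\cP$. We seek a $K$-fixed point whose orbit is totally geodesic. The Bochner method of Matsushima, Corlette, Mok--Siu--Yeung and Jost--Yau \cite{Mat,Co92,MSY,JY} bounds the second derivative $H$ of an orbit map by its Laplacian $T$. This quantitative use of the method is due to Fisher--Hitchman \cite{FH}. So it is enough to solve $T=0$.

The difficulty is existence. For matrices and cocompact lattices, a solution exists exactly when the representation is completely reducible \cite{Co88}, and the proof uses local compactness. We follow the continuity path of Uhlenbeck--Yau \cite{UY} and solve $T=\eps\sigma$ at a point $e^{2\sigma}\in\cP$. The new ingredient is a direct proof that the path $\eps\mapsto\sigma$ has finite length. It has three steps.
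\begin{enumerate}
\item An exact identity bounds $\ip{w,T}$ by $\|T\|_2$ times the second derivatives of $w$, for every test operator $w$. So the path cannot drift in an almost parallel direction.
\item The elliptic estimate for those second derivatives depends on the operator norm of the derivative $A$ of the orbit map, which is not under control. We truncate $A$ at height $\lambda$. The resulting relative error is about $\eps r^2/\lambda$, where $r$ is the size of $\sigma$.
\item The spectral measure of $\sigma$ has Gaussian tails, so $r$ is essentially $\eps^{-1/2}$. Taking $\lambda$ of order $\eps^{-1/4}$ gives the integrable speed bound $\|\partial_\eps\sigma\|_2\le C\eps^{-15/16}$.
\end{enumerate}
No finite dimensional superrigidity theorem is used.

\subsection{Organization}

\begin{itemize}
\item \S\ref{sec:abelian} contains two illustrations, which the proofs do not use.
\item \S\ref{sec:prelim} sets up a differential calculus for cocycles.
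\item \S\ref{sec:bochner} proves the Bochner inequality and the estimate for $\ip{w,T}$.
\item \S\ref{sec:path} constructs the continuity path, and \S\ref{sec:length} bounds its length.
\item \S\ref{sec:proofs} proves Theorems \ref{thm:main}--\ref{thm:almost}.
\item Appendix \ref{sec:glossary} lists the notation.
\end{itemize}

\section{The abelian case and a counterexample}\label{sec:abelian}

\subsection{Scalar cocycles from property (T)}

Let $M=\C$ in Theorem \ref{thm:cocycle}. Then $\log|c|$ is an additive cocycle with values in $\rL^2(X,\mu)$. Since $G$ has property (T), there is a real $\sigma\in\rL^2(X,\mu)$ with $\log|c(g,x)|=\sigma(gx)-\sigma(x)$. The decomposition holds with $b=e^\sigma$ and $\rho$ trivial. This explains why $\GL^2(M,\tau)$ is the natural group in which to look for $b$.

\subsection{A counterexample}\label{sec:counter}

\begin{prop}
For every admissible lattice $\Gamma$ there is a homomorphism $\pi:\Gamma\to M^\times$ for which the operator $b$ of Theorem \ref{thm:main} cannot be chosen in $M^\times$.
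\end{prop}

\begin{proof}
The group $\Gamma$ is finitely generated and linear. So it has decreasing finite index normal subgroups $\Gamma_k$, $k\ge1$, with trivial intersection. Let $M=\prod_kB(\ell^2(\Gamma/\Gamma_k))$, with weight $2^{-k}$ on the $k$-th normalized trace. On the $k$-th block, let $\pi$ be the regular representation conjugated by the multiplication operator $2^{l}$, where $l$ is word length in $\Gamma/\Gamma_k$. Then $\|\pi(\gamma)\|_\infty$ is $2$ raised to the word length of $\gamma$ in $\Gamma$. Thus $\pi$ takes values in $M^\times$ and is not uniformly bounded.

Suppose $b^{-1}\pi b=\rho u$. On the $k$-th block, $\rho(\gamma)=u(\gamma)^{-1}$ commutes with $\rho(G)$ for all $\gamma\in\Gamma_k$. By the Borel Density Theorem, $\rho(G)$ is abelian on this block, hence trivial. So $b^{-1}\pi b$ is unitary, which is impossible for $b\in M^\times$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

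Until \S\ref{sec:cocycles}, fix $(M,\tau)$ and an action $\alpha$ of $G$ on $M$ by trace-preserving $*$-automorphisms. No continuity of $\alpha$ is required. Let $e_1,\dots,e_n$ be an orthonormal basis of $\fp$ for the Killing form $B$. Recall that $\sum_i(\ad e_i)^2=\frac12$ on $\fp$ and that $[\fp,\fp]=\fk$. The $2$-norm of a finite family of operators is the square root of the sum of their squared $2$-norms.

\subsection{Smooth cocycles}

A {\bf cocycle} is a map $c:G\to M^\times$ with $c_{gg'}=c_g\alpha_g(c_{g'})$. For $b\in M^\times$ define the cocycle $c^b_g=b^{-1}c_g\alpha_g(b)$, so that $(c^b)^{b'}=c^{bb'}$. A cocycle gives two linear actions of $G$ on $M$:
$$\theta_g(x)=c_g\alpha_g(x)c_g^*,\qquad\beta_g(x)=c_g\alpha_g(x)c_g^{-1}.$$
The first preserves adjoints and positivity. The second preserves products and the trace. They are related by $\theta_g(x)=\beta_g(x)\theta_g(1)$.

\begin{defn}
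A cocycle $c$ is {\bf smooth} if $c_k$ is unitary for all $k\in K$ and $g\mapsto\theta_g(1)$ is $C^\infty$ in operator norm. In that case $\cA$ denotes the set of $x\in M$ for which $g\mapsto\theta_g(x)$ is $C^\infty$ in operator norm. Its self-adjoint $K$-fixed elements form $\cA_K$.
\end{defn}

The set $\cA$ could equally be defined with $\beta$. Hence it is a unital $*$-algebra, closed under holomorphic functional calculus. If $h$ is positive, invertible, fixed by $\theta_K$ and has a smooth $\theta$-orbit, then $c^{h^{1/2}}$ is smooth. In particular, if $c$ is smooth and $\sigma\in\cA_K$, then $c^{\exp\sigma}$ is smooth, with the same $\cA$ and $\cA_K$.

Let $c$ be smooth. For $\xi\in\fg$, let $\Theta_\xi$ and $D_\xi$ be the derivatives of $\theta$ and $\beta$ on $\cA$. Both are representations of $\fg$. Define
$$A_\xi=\tfrac12\Theta_\xi1,\qquad\nabla_\xi x=\Theta_\xi x-A_\xi x-xA_\xi=D_\xi x-[A_\xi,x].$$
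Then $A_\xi$ is self-adjoint, and it vanishes for $\xi\in\fk$. The first formula shows that $\nabla_\xi$ preserves adjoints. The second shows that it is a derivation with $\tau\circ\nabla_\xi=0$. We abbreviate the subscript $e_i$ to $i$ and set
$$H_{ij}=\nabla_iA_j,\qquad F_{ij}=[A_i,A_j],\qquad T=\sum_iH_{ii}.$$
We call $T$ the {\bf tension} of $c$. Finally, put
$$\partial_i=\nabla_i,\qquad\partial_{n+i}=\sqrt{-1}\,[A_i,\cdot\,],\qquad\sL=-\sum_{I=1}^{2n}\partial_I^2.$$
Each $\partial_I$ is a skew-symmetric $*$-derivation. We write $\partial w=(\partial_Iw)_I$ and $\partial^2w=(\partial_I\partial_Jw)_{I,J}$. Since $T$ and $\sL$ do not depend on the orthonormal basis, $T\in\cA_K$ and $\sL\cA_K\subset\cA_K$.

\begin{lem}
For $\xi,\eta\in\fg$,
\begin{equation}\label{eq:structure}
\nabla_\xi A_\eta-\nabla_\eta A_\xi=A_{[\xi,\eta]},\qquad[\nabla_\xi,\nabla_\eta]=\nabla_{[\xi,\eta]}-\ad[A_\xi,A_\eta].
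\end{equation}
In particular $H_{ij}=H_{ji}$. Moreover, for $\xi,\eta,\zeta\in\fp$,
\begin{align}
[\nabla_\xi,\nabla_\eta]A_\zeta&=A_{[[\xi,\eta],\zeta]}-[[A_\xi,A_\eta],A_\zeta],\label{eq:ricci}\\
\sL A_j&=\tfrac12A_j-\nabla_jT.\label{eq:LA}
\end{align}
\end{lem}

\begin{proof}
Antisymmetrize $\Theta_\xi\Theta_\eta1=2\nabla_\xi A_\eta+2(A_\xi A_\eta+A_\eta A_\xi)$ to get the first identity. The second follows by substituting $D=\nabla+\ad A$ in $[D_\xi,D_\eta]=D_{[\xi,\eta]}$. For $Z\in\fk$ the first identity reads $\nabla_ZA_\zeta=A_{[Z,\zeta]}$, which gives (\ref{eq:ricci}). Finally,
$$\sum_i\nabla_i\nabla_iA_j=\sum_i\nabla_i\nabla_jA_i=\nabla_jT-\tfrac12A_j+\sum_i[A_i,[A_i,A_j]].\qedhere$$
\end{proof}

\subsection{Functional calculus}

For self-adjoint $s\in M$, left and right multiplication $L_s,R_s$ are commuting self-adjoint operators on $\rL^2(M,\tau)$. For $\phi\in C^1(\R)$, let $\phi^{[1]}_s$ be the divided difference $(\phi(x)-\phi(y))/(x-y)$ evaluated at $(L_s,R_s)$. With $d=L_s-R_s$, define
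$$\sQ_s=d\coth d,\qquad\sS_s=d/\sinh d.$$

\begin{lem}\label{lem:fc}
Let $s,w\in M$ be self-adjoint and let $\phi\in C^1(\R)$ be non-decreasing.
\begin{enumerate}
\item If $\phi'(t)$ is a non-decreasing function of $|t|$, then $\|\phi_s^{[1]}w\|_2\le2\|\phi'(s)w\|_2$ and $\ip{w,\phi^{[1]}_sw}\le2\tau(\phi'(s)w^2)$.
\item We have $0\le\sS_s\le1\le\sQ_s\le1+2\|s\|_\infty$ on $\rL^2(M,\tau)$. Also $\sQ_ss=s$ and $\|\sS_sw\|_\infty\le\|w\|_\infty$.
\item $\ip{\phi(w),\sQ_sw}\ge\tau(\phi(w)w)$.
\item If $w,x\in\cA$, then $\ip{\phi(w),\partial_Ix}=-\ip{\phi_w^{[1]}\partial_Iw,x}$. Hence
$$\ip{\phi(w),\sL w}=\sum_I\ip{\partial_Iw,\phi_w^{[1]}\partial_Iw},$$
and every term of this sum is non-negative.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The divided difference lies between $0$ and $\phi'(x)+\phi'(y)$.

(2) and (3). The operator $P_k=\pi^2k^2/(\pi^2k^2+d^2)$ is the average of the maps $x\mapsto e^{its}xe^{-its}$ against the probability density $\frac{\pi k}2e^{-\pi k|t|}$. We have
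$$\sS_s=\prod_{k\ge1}P_k,\qquad\sQ_s=1+2\sum_{k\ge1}(1-P_k).$$
Together with $t\coth t\le1+|t|$, this gives (2). For (3) it suffices to check $\tau(\phi(w)(uwu^*-w))\le0$ for unitary $u$. This holds because the trace of a primitive of $\phi$ is a convex function on self-adjoint operators, with gradient $\phi(w)$ at $w$, and it has the same value at $w$ and $uwu^*$.

(4) For a polynomial $\phi$, the Leibniz rule gives $\partial_I\phi(w)=\phi^{[1]}_w\partial_Iw$. In general, approximate $\phi$ by polynomials in $C^1$ on an interval containing the spectrum of $w$.
\end{proof}

\subsection{Geodesics}

The next lemma is the Jacobi field formula of the space $\cP$.

\begin{lem}\label{lem:jacobi}
Let $c^0$ be smooth, with associated $A^0$ and $\nabla^0$. Let $\sigma\in\cA_K$, and let $A$ and $\nabla$ belong to $(c^0)^{\exp\sigma}$. Then
$$\nabla^0_i\sigma=\sS_\sigma A_i-\sQ_\sigma A_i^0,\qquad\nabla_i\sigma=\sQ_\sigma A_i-\sS_\sigma A_i^0.$$
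\end{lem}

\begin{proof}
Put $h=e^{2\sigma}$ and $d=L_\sigma-R_\sigma$. By definition,
$$2A_i=e^{-\sigma}(\nabla_i^0h+A_i^0h+hA_i^0)e^{-\sigma}.$$
Since $\nabla^0_ih=\frac{e^{2L_\sigma}-e^{2R_\sigma}}{d}\nabla^0_i\sigma$, this says
$$A_i=\frac{\sinh d}d\nabla^0_i\sigma+(\cosh d)A_i^0.$$
That is the first formula. The second follows by exchanging the two cocycles and replacing $\sigma$ with $-\sigma$.
\end{proof}

\begin{lem}\label{lem:geodesic}
If $c$ is smooth and $\xi\in\fp$, then
$$\|\tfrac12\log\theta_{\exp\xi}(1)-A_\xi\|_2\le\tfrac12\|\nabla_\xi A_\xi\|_2.$$
\end{lem}

\begin{proof}
Write $h_t=\theta_{\exp t\xi}(1)=e^{2s_t}$. Then $\dot h=\nabla_\xi h+A_\xi h+hA_\xi$. By the calculation above, $\dot s=\nabla_\xi s+\sQ_sA_\xi$. Let $z=s-tA_\xi$. Since $(\sQ_s-1)s=0$,
$$\dot z=\nabla_\xi z+t\nabla_\xi A_\xi-t^{-1}(\sQ_s-1)z.$$
Pairing with $z$ gives $\frac12\frac d{dt}\|z\|_2^2\le t\|\nabla_\xi A_\xi\|_2\|z\|_2$. Integrate from $z_0=0$.
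\end{proof}

\section{Second order estimates}\label{sec:bochner}

In this section $c$ is any smooth cocycle, and constants depend only on $G$.

\subsection{The Bochner inequality}

The next proposition is the operator form of the inequality in \cite{MSY,JY,FH}. We include a proof that covers all our groups at once.

\begin{prop}\label{prop:bochner}
$\|H\|_2\le C\|T\|_2$.
\end{prop}

Embed $\fk$ in $\mathfrak{so}(\fp)$ by $\ad$, and give $\mathfrak{so}(\fp)$ the inner product $\operatorname{Tr}(\omega^t\omega')$. Let $(\omega_a)$ be an orthonormal basis of $\fk$, and let $\Omega=-\sum_a\omega_a\otimes\omega_a$ act on $\fp\otimes\fp$.

\begin{lem}\label{lem:casimir}
There is $\kappa<\frac12$ with $\Omega\le\kappa$.
\end{lem}

\begin{proof}
Let $\kappa$ be the largest value of $|\mu|^2$ over the weights $\mu$ of the $\fk$-module $\fp_\C$. Let $V_\mu,V_\nu\subset\fp_\C$ be irreducible, with highest weights $\mu,\nu$. On a constituent $V_\zeta\subset V_\mu\otimes V_\nu$, the operator $2\Omega$ is the scalar $q(\zeta)-q(\mu)-q(\nu)$, where $q$ is the Casimir eigenvalue. Since $\mu+\nu-\zeta$ is a sum of positive roots, $q(\zeta)\le q(\mu+\nu)$. So $\Omega\le(\mu,\nu)\le\kappa$ on $V_\zeta$.

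Choose a weight $\mu$ and a unit vector $Z$ in the Cartan subalgebra of $\fk$ with $|\mu(Z)|^2=\kappa$. The weights come in opposite pairs, and $\sum_\nu|\nu(Z)|^2=1$ when they are counted with multiplicity. Hence $\kappa\le\frac12$, and equality forces $\ad Z$ to have rank two on $\fp$. We exclude this. Such a $Z$ lies in one simple factor, so we may assume that $\fg$ is simple.

For $\mathfrak{sp}(m,1)$ the weights are $\pm\varepsilon_0\pm\varepsilon_i$, $1\le i\le m$. For $\mathfrak f_4^{(-20)}$ they are $\frac12(\pm\varepsilon_1\pm\varepsilon_2\pm\varepsilon_3\pm\varepsilon_4)$. In both cases they still span after one opposite pair is removed. So rank two is impossible.

Suppose the real rank is at least two, and let $\fa\subset\fp$ be maximal abelian. The skew form $B([Z,\xi],\eta)=B(Z,[\xi,\eta])$ has rank two and vanishes on $\fa$. Hence $\fa\cap\ker\ad Z$ has codimension at most one in $\fa$. By the restricted root decomposition of $Z$, this subspace is $\fa$ or an intersection of root hyperplanes. So it contains a root hyperplane. The same holds for every $\Ad(k)Z$.

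Since $K$ is connected and analytic, and there are finitely many roots, a single hyperplane $\fa_0\ne0$ works for all $k\in K$. Then $\ad Z$ vanishes on the span of $\Ad(K)\fa_0$. This span is $\fp$ by irreducibility, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bochner}]
For $\omega\in\mathfrak{so}(\fp)$ put
$$q_H(\omega)=\sum_{i,j,k,l}\omega_{ij}\omega_{kl}\ip{H_{ik},H_{jl}}=\ip{H,(\omega\otimes\omega)H}.$$
Computing in the basis of elementary rotations, the trace of this quadratic form is $\frac12(\|T\|_2^2-\|H\|_2^2)$.

If $\omega\perp\fk$, then $\sum\omega_{ij}[e_i,e_j]=0$. Write $F_\omega=\sum\omega_{ij}F_{ij}$, a skew-adjoint operator. Integration by parts and (\ref{eq:structure}) give
$$q_H(\omega)=-\tfrac12\sum\omega_{ij}\omega_{kl}\ip{A_k,[\nabla_i,\nabla_j]A_l}=\tfrac12\sum\omega_{kl}\tau(A_k[F_\omega,A_l])=\tfrac12\|F_\omega\|_2^2\ge0.$$
The trace of $q_H$ on $\fk$ is $-\ip{H,\Omega H}\ge-\kappa\|H\|_2^2$. Therefore $(1-2\kappa)\|H\|_2^2\le\|T\|_2^2$.
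\end{proof}

\subsection{Testing the tension}

\begin{lem}\label{lem:identity}
For self-adjoint $w\in\cA$,
$$\tfrac12\ip{w,T}=\sum_{i,j}\big\langle\nabla_i\nabla_jw+[A_i,[A_j,w]],\ \delta_{ij}T-H_{ij}\big\rangle.$$
\end{lem}

\begin{proof}
By (\ref{eq:LA}),
\begin{align*}
\tfrac12\ip{w,T}&=-\sum_j\ip{\nabla_jw,\sL A_j+\nabla_jT}\\
&=\sum_{i,j}\ip{\nabla_i\nabla_jw,\delta_{ij}T-H_{ij}}-\sum_{i,j}\ip{[A_i,\nabla_jw],F_{ij}}.
\end{align*}
Substitute $[A_i,\nabla_jw]=\nabla_j[A_i,w]-[H_{ij},w]$. The terms containing $[H_{ij},w]$ cancel, because $H$ is symmetric and $F$ is antisymmetric. Also $\sum_j\nabla_jF_{ij}=[A_i,T]-\sum_j[A_j,H_{ij}]$. Since each $[A_i,\cdot\,]$ is symmetric on $\rL^2(M,\tau)$,
$$-\sum_{i,j}\ip{[A_i,\nabla_jw],F_{ij}}=\sum_i\ip{[A_i,[A_i,w]],T}-\sum_{i,j}\ip{[A_j,[A_i,w]],H_{ij}}.\qedhere$$
\end{proof}

For $\lambda\ge1$ define
$$f_\lambda(t)=\max(-\lambda,\min(t,\lambda)),\qquad g_\lambda(t)=t-f_\lambda(t),\qquad E_\lambda^2=\sum_{i,j}\|[A_i,g_\lambda(A_j)]\|_2^2.$$

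\begin{prop}\label{prop:test}
For $w\in\cA_K$ and $\lambda\ge1$,
$$|\ip{w,T}|\le C\|T\|_2\Big(\|\sL w\|_2+\lambda\|\partial w\|_2+\|w\|_\infty(\|T\|_2+E_\lambda)\Big).$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:identity} and Proposition \ref{prop:bochner}, $|\ip{w,T}|\le C\|T\|_2\|\partial^2w\|_2$. So it suffices to bound $\|\partial^2w\|_2$ by a constant times the expression in parentheses. Put $\delta=\|T\|_2+E_\lambda$.

Since $f_\lambda$ is $1$-Lipschitz, $\|[f_\lambda(A_i),x]\|_2\le\|[A_i,x]\|_2$ for all $x\in M$. Let $\tilde F_{ij}=[f_\lambda(A_i),f_\lambda(A_j)]$. Then $F_{ij}-\tilde F_{ij}=[A_i,g_\lambda(A_j)]+[g_\lambda(A_i),f_\lambda(A_j)]$. Using the Jacobi identity for the last bound, we obtain
\begin{equation}\label{eq:Ftilde}
\|F-\tilde F\|_2\le2E_\lambda,\qquad\|\tilde F_{ij}\|_\infty\le2\lambda^2,\qquad\|[\tilde F_{ij},w]\|_2\le4\lambda\|\partial w\|_2.
\end{equation}
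Two integrations by parts give
\begin{equation}\label{eq:hessian}
\|\partial^2w\|_2^2=\|\sL w\|_2^2+\tfrac12\sum_{I,J}\|[\partial_I,\partial_J]w\|_2^2-\sum_{I,J}\ip{\partial_Jw,[\partial_I,\partial_J]\partial_Iw}.
\end{equation}
The commutators are
$$[\partial_i,\partial_j]=\nabla_{[e_i,e_j]}-\ad F_{ij},\qquad[\partial_i,\partial_{n+j}]=\sqrt{-1}\ad H_{ij},\qquad[\partial_{n+i},\partial_{n+j}]=-\ad F_{ij}.$$
For $Z\in\fk$ we have $\nabla_Zw=0$ and $\nabla_Z\nabla_iw=\nabla_{[Z,e_i]}w$. So (\ref{eq:Ftilde}), (\ref{eq:hessian}) and H\"older's inequality imply
$$\|\partial^2w\|_2^2\le\|\sL w\|_2^2+C\lambda^2\|\partial w\|_2^2+C\delta^2\|w\|_\infty^2+C\delta\max_I\|\partial_Iw\|_4^2.$$
Finally,
$$\|\partial_Iw\|_4^4=-\tau\big(w\,\partial_I((\partial_Iw)^3)\big)\le3\|w\|_\infty\|\partial_Iw\|_4^2\|\partial^2w\|_2.$$
Hence the last term of the previous inequality is at most $C\delta\|w\|_\infty\|\partial^2w\|_2$. Absorbing $\|\partial^2w\|_2$ into the left side finishes the proof.
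\end{proof}

\section{The continuity path}\label{sec:path}

\subsection{The linear equation}

Let $c$ be smooth. Let $C^s$ be the space of $x\in M$ whose orbit map $g\mapsto\theta_g(x)$ is of H\"older class $C^s$ in operator norm, normed on a fixed coordinate ball around $1\in G$. By equivariance, any other relatively compact ball gives an equivalent norm. Comparing $\theta$ with $\beta$ shows that $C^s$ is a Banach algebra, up to equivalence of norms, and that it is inverse-closed in $M$. So holomorphic functional calculus defines smooth maps on it. Let $C_K^s$ be the self-adjoint $K$-fixed part, and let $\Delta=\sum_i\Theta_i^2$.

The orbit map of $x\in C^2_K$ descends to $G/K$. Its Laplace--Beltrami derivative is the orbit map of $\Delta x$. Compose with linear functionals of norm one and apply the scalar interior estimates \cite[Chapters 6 and 8]{GT}. For $0<t\le1$ and $s\in\{\frac12,\frac32,\dots\}$ this gives
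\begin{align}
\max_i\|\Theta_ix\|_\infty&\le C(t\|\Delta x\|_\infty+t^{-1}\|x\|_\infty),\label{eq:grad}\\
\|x\|_{C^{3/2}}&\le C(\|\Delta x\|_\infty+\|x\|_\infty),\label{eq:holder}\\
\|x\|_{C^{s+2}}&\le C(\|\Delta x\|_{C^s}+\|x\|_\infty).\label{eq:schauder}
\end{align}
The last estimate includes the assertion that $x\in C^{s+2}$ when $\Delta x\in C^s$. The usual interpolation inequalities between H\"older norms hold for the same reason. In this subsection constants may depend on all the data.

\begin{lem}\label{lem:linear}
Let $\sigma\in\cA_K$ and $\eps>0$. Then $\sL+\eps\sQ_\sigma:C_K^{5/2}\to C_K^{1/2}$ is an isomorphism, and its inverse preserves $\cA_K$. The operator $\eps(\sL+\eps\sQ_\sigma)^{-1}$ is a contraction for $\|\cdot\|_2$ and for $\|\cdot\|_\infty$.
\end{lem}

\begin{proof}
We can write $\sQ_\sigma x$ as a double Cauchy integral of $(z-\sigma)^{-1}x(z'-\sigma)^{-1}$ over contours near the real axis. So $\sQ_\sigma$ is bounded on $M$ and on every $C^s$. Thus $\sL+\eps\sQ_\sigma=-\Delta+V$, where $V:C^{s+1}\to C^s$ is bounded for all $s\ge0$.

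Let $t\ge0$ and $w\in C_K^{5/2}$. Apply Lemma \ref{lem:fc}(3,4) with $\phi(x)=x^{p-1}$ and $p$ even. The proof of that lemma needs only two derivatives of $w$. We get
\begin{equation}\label{eq:max}
\eps\|w\|_p\le\|(t-\Delta+V)w\|_p.
\end{equation}
This also holds for $p=\infty$, by passing to the limit. The contraction statement is the case $t=0$.

The norm of $\theta_g$ grows at most exponentially in $|g|$. So for large $t$, convolution with the Green kernel of $t-\Delta$ on $G/K$ inverts $t-\Delta:C_K^{5/2}\to C^{1/2}_K$, and $t\|w\|_\infty\le C\|(t-\Delta)w\|_\infty$. By (\ref{eq:grad}),
$$\|Vw\|_\infty\le Ct^{-1/2}\|(t-\Delta)w\|_\infty.$$
Fix $t_0$ so large that this coefficient is at most $\frac12$.

Join $t_0-\Delta$ to $t_0-\Delta+V$, and then to $-\Delta+V$, by line segments. Every operator $U$ on this path satisfies $\|w\|_\infty\le C\|Uw\|_\infty$, by the last paragraph on the first segment and by (\ref{eq:max}) on the second. By (\ref{eq:schauder}) and interpolation, $\|w\|_{C^{5/2}}\le C\|Uw\|_{C^{1/2}}$. The method of continuity \cite[Theorem 5.2]{GT} shows that every such $U$ is onto. Higher regularity follows by iterating (\ref{eq:schauder}).
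\end{proof}

\subsection{The reference cocycle}\label{sec:reference}

From here through \S\ref{sec:general}, let $c$ be a cocycle such that
\begin{equation}\label{eq:hyp}
g\mapsto c_gc_g^*\text{ is weakly measurable, and }\|c_g\|_\infty\le L\text{ for }|g|\le1.
\end{equation}
The cocycle identity gives $\|c_g^{\pm1}\|_\infty\le L^{|g|+1}$. Unless stated otherwise, constants now depend only on $G$ and $L$.

Fix a smooth, compactly supported, left $K$-invariant probability density $\varphi$ on $G$. Define $h_1=\int\varphi(g)c_gc_g^*\,dg$ as a weak$^*$ integral. This operator is positive, invertible and $\theta_K$-fixed. The derivatives of its orbit map are obtained by differentiating $\varphi$. So $c^1=c^{h_1^{1/2}}$ is smooth. Let $T^1$ be its tension and put
$$b_0=h_1^{1/2}e^{-T^1},\qquad c^0=c^{b_0}.$$
Objects belonging to $c^0$ carry a superscript $0$. By construction there is $a=a(G,L)\ge1$ with
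$$\|b_0^{\pm1}\|_\infty,\ \|A_i^0\|_\infty,\ \|T^0\|_\infty\le a.$$

For $\sigma\in\cA_K$, the symbols $A,\nabla,H,T,\sL,E_\lambda$ will refer to the cocycle $(c^0)^{\exp\sigma}$. We write $\sQ,\sS$ for $\sQ_\sigma,\sS_\sigma$. We study the equation
\begin{equation}\label{eq:path}
T=\eps\sigma,\qquad0<\eps\le1.
\end{equation}
The cocycle $c^0$ was chosen so that $\sigma=T^1$ is a solution for $\eps=1$. This way of starting the path is taken from \cite{LT}.

\subsection{Gaussian tails}

The first bound below is the usual maximum principle, compare \cite{UY,Si}. The second is much stronger for small $\eps$.

\begin{lem}\label{lem:gauss}
Every solution of (\ref{eq:path}) satisfies $\|\sigma\|_\infty\le a/\eps$. It also satisfies $\|\sigma\|_p\le a\sqrt{np/\eps}$ for every even $p\ge2$.
\end{lem}

\begin{proof}
Let $\phi(t)=t^{p-1}$. On $n$-tuples define the semi-inner product $(x,y)_\phi=\sum_i\ip{x_i,\phi_\sigma^{[1]}y_i}$, with seminorm $|\cdot|_\phi$. The operators $\phi^{[1]}_\sigma$, $\sQ$ and $\sS$ commute. By Lemmas \ref{lem:fc} and \ref{lem:jacobi},
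\begin{align*}
\ip{\phi(\sigma),T}&=-(\sQ A-\sS A^0,A)_\phi\le-|A|_\phi^2+|A^0|_\phi|A|_\phi,\\
\ip{\phi(\sigma),T^0}&=-(\sS A-\sQ A^0,A^0)_\phi\ge|A^0|_\phi^2-|A^0|_\phi|A|_\phi.
\end{align*}
The first left side equals $\eps\|\sigma\|_p^p$. Subtracting shows that it is at most $\ip{\phi(\sigma),T^0}\le a\|\sigma\|_p^{p-1}$. Let $p\to\infty$ to get the first claim. The first line and Lemma \ref{lem:fc}(1) also give
$$\eps\|\sigma\|_p^p\le\tfrac14|A^0|_\phi^2\le npa^2\|\sigma\|_p^{p-2}.\qedhere$$
\end{proof}

\subsection{Existence}

\begin{prop}\label{prop:exist}
There are solutions $\sigma=\sigma_\eps\in\cA_K$ of (\ref{eq:path}) for all $0<\eps\le1$, forming a $C^1$ path in operator norm. They satisfy
\begin{equation}\label{eq:velocity}
-\eps\,\partial_\eps\sigma=\sS v,\qquad\text{where}\quad v=\eps(\sL+\eps\sQ)^{-1}\sigma.
\end{equation}
\end{prop}

\begin{proof}
Write $b=e^\sigma$, $h=b^2$ and $h_{,i}=\Theta_i^0h$. Define
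$$P(h)=\Delta^0h-\sum_ih_{,i}h^{-1}h_{,i}.$$
We have $\Theta_i^0(bxb)=b(\Theta_ix)b$ and $\Delta1=2T+4\sum_i A_i^2$. So $P(h)=2bTb$, and (\ref{eq:path}) becomes
\begin{equation}\label{eq:h}
P(h)-\eps h\log h=0.
\end{equation}
The left side is a smooth map from the positive invertible elements of $C_K^{5/2}$ to $C_K^{1/2}$. Its zeros lie in $\cA_K$ by (\ref{eq:schauder}).

We linearize in the direction $bwb$. Put $s_i=L_{A_i}+R_{A_i}$, so that $\Theta_i=\nabla_i+s_i$. After removing the outer factors $b$, the derivative of $P$ is
$$\sum_i\big(\Theta_i^2w-2s_i\Theta_iw+4A_iwA_i\big)=-\sL w+Tw+wT.$$
In the same way, the derivative of $h\log h$ is $\sigma w+w\sigma+\sQ w$, because
$$\frac{2xe^{2x}-2ye^{2y}}{e^{2x}-e^{2y}}=x+y+(x-y)\coth(x-y).$$
At a solution the linearization of (\ref{eq:h}) is therefore $-(\sL+\eps\sQ)$. By Lemma \ref{lem:linear} and the Implicit Function Theorem, each solution lies on a locally unique $C^1$ path of solutions in $C^{5/2}_K$. Differentiating (\ref{eq:h}) gives $-\eps\partial_\eps h=2bvb$. Since $\partial_\eps h=2b(\sS^{-1}\partial_\eps\sigma)b$, this is (\ref{eq:velocity}).

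Suppose the path starting at $\eps=1$ is defined on $(\eps_0,1]$ with $\eps_0>0$. We show that it extends. For the rest of this proof, constants may depend on $\eps_0$ and $c^0$. Let $y=\partial_\eps h$. By Lemmas \ref{lem:gauss} and \ref{lem:linear}, the operators $h^{\pm1}$ and $y$ are bounded in operator norm. Put $m(\eps)=1+\max_i\|h_{,i}\|_\infty$. Differentiating (\ref{eq:h}) gives
$$\|\Delta^0y\|_\infty\le C\big(m\max_i\|y_{,i}\|_\infty+m^2\big).$$
Apply (\ref{eq:grad}) with $t=1/(C'm)$ and $C'$ large. The first term is absorbed, leaving $\max_i\|y_{,i}\|_\infty\le Cm$. By Gr\"onwall's inequality, $m$ is bounded on $(\eps_0,1]$.

Now (\ref{eq:h}), (\ref{eq:holder}) and (\ref{eq:schauder}) bound $h$ successively in $C^{3/2}$, $C^{5/2}$ and $C^{7/2}$. Since $y$ is bounded, $h$ converges in operator norm as $\eps\downarrow\eps_0$. By interpolation it converges in $C^{5/2}$. The limit is an invertible solution, so the path extends past $\eps_0$.
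\end{proof}

\section{The length of the path}\label{sec:length}

\subsection{The large part of the derivative}

\begin{lem}\label{lem:tail}
Let $\sigma$ solve (\ref{eq:path}), and suppose $\sigma=\sigma'+\sigma''$ with $\|\sigma'\|_\infty\le r$. Then for $\lambda\ge4a$,
$$E_\lambda+\sum_j\|g_\lambda(A_j)\|_2\le C\big((1+r/\lambda)\|T\|_2+\|\sigma''\|_2\big).$$
\end{lem}

\begin{proof}
Let $\chi$ be the odd function with $\chi'(t)=\min\big(1,(2|t|/\lambda-1)_+^2\big)$. It vanishes on $[-2a,2a]$, and $\chi'=1$ outside $[-\lambda,\lambda]$. By scaling to $\lambda=1$ one checks that
\begin{equation}\label{eq:chi}
\lambda^2\chi'(t)^2+g_\lambda(t)^2\le Ct\chi(t).
\end{equation}
Put $Y^2=\sum_j\tau(A_j\chi(A_j))$. By Lemma \ref{lem:jacobi} and Lemma \ref{lem:fc}(2,3),
$$\ip{\chi(A_j),\nabla_j\sigma}=\ip{\chi(A_j),\sQ A_j-\sS A_j^0}\ge\tau(A_j\chi(A_j))-a\,\tau(|\chi(A_j)|)\ge\tfrac12\tau(A_j\chi(A_j)).$$
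By Lemma \ref{lem:fc}(4,1), the left side is at most
$$2\|H_{jj}\|_2\|\chi'(A_j)\sigma\|_2\le2\|H\|_2\big(r\|\chi'(A_j)\|_2+\|\sigma''\|_2\big).$$
Sum over $j$, and use (\ref{eq:chi}) and Proposition \ref{prop:bochner}. This gives $Y^2\le C\|T\|_2(rY/\lambda+\|\sigma''\|_2)$. Hence
$$Y\le C\big((1+r/\lambda)\|T\|_2+\|\sigma''\|_2\big).$$
By (\ref{eq:chi}), $\|g_\lambda(A_j)\|_2\le CY$.

It remains to bound $E_\lambda$. Since $0\le g_\lambda'\le\chi'\le1$ almost everywhere,
$$(g_\lambda(x)-g_\lambda(y))^2\le(x-y)(\chi(x)-\chi(y)).$$
Evaluating at $(L_{A_j},R_{A_j})$ gives $\|[A_i,g_\lambda(A_j)]\|_2^2\le\ip{\partial_{n+i}A_j,\chi^{[1]}_{A_j}\partial_{n+i}A_j}$. So by Lemma \ref{lem:fc}(4) and (\ref{eq:LA}),
$$E_\lambda^2\le\sum_j\ip{\chi(A_j),\sL A_j}=\tfrac12Y^2+\sum_j\ip{\chi^{[1]}_{A_j}H_{jj},T}\le\tfrac12Y^2+C\|T\|_2^2.\qedhere$$
\end{proof}

\subsection{The speed bound}

\begin{prop}\label{prop:length}
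The path of Proposition \ref{prop:exist} satisfies $\|\partial_\eps\sigma\|_2\le C\eps^{-15/16}$. Hence $\sigma$ converges in $\rL^2(M,\tau)$, as $\eps\to0$, to a self-adjoint $\bar\sigma$ with $\|\bar\sigma\|_2\le C$. Moreover,
$$\|H\|_2\to0\qquad\text{and}\qquad\|g_{4a}(A_j)\|_2\to0\quad(1\le j\le n).$$
\end{prop}

\begin{proof}
Put $N=1+\|\sigma\|_2$ and $r=\eps^{-9/16}$. Then $\|T\|_2\le\eps N$. Lemma \ref{lem:gauss} with $p=50$ gives
$$\|g_r(\sigma)\|_2\le r^{-24}\|\sigma\|_{50}^{25}\le C\eps^{27/2-25/2}=C\eps.$$
Let $\sigma'$ be a real polynomial in $\sigma$ with $\|\sigma'-f_r(\sigma)\|_\infty\le\eps$, and let $\sigma''=\sigma-\sigma'$. Then
\begin{equation}\label{eq:split}
\sigma'\in\cA_K,\qquad\|\sigma'\|_\infty\le2r,\qquad\|\sigma'\|_2\le N,\qquad\|\sigma''\|_2\le C\eps.
\end{equation}

Define $w=\eps(\sL+\eps\sQ)^{-1}\sigma'$, and let $v$ be as in (\ref{eq:velocity}). By Lemma \ref{lem:linear},
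$$\|w\|_\infty\le2r,\qquad\|w\|_2\le N,\qquad\|v-w\|_2\le C\eps.$$
Pairing the equation for $w$ with $w$ gives
$$\|\partial w\|_2^2+\eps\ip{w,\sQ w}\le\eps N^2.$$
By Lemmas \ref{lem:fc}(2) and \ref{lem:gauss}, $\sQ\le C/\eps$. So $\|\sQ w\|_2^2\le CN^2/\eps$. Since $\sL w=\eps\sigma'-\eps\sQ w$, we conclude that
$$\|\partial w\|_2+\|\sL w\|_2\le C\eps^{1/2}N.$$

Take $\lambda=4a\eps^{-1/4}$. Lemma \ref{lem:tail} and (\ref{eq:split}) give $\|T\|_2+E_\lambda\le C\eps^{11/16}N$. By Proposition \ref{prop:test},
$$\eps\ip{w,\sigma}=\ip{w,T}\le C\eps N\big(\eps^{1/2}+\eps^{1/4}+\eps^{-9/16}\eps^{11/16}\big)N\le C\eps^{9/8}N^2.$$
Pairing the equation for $v$ with $v$ shows $\|v\|_2^2\le\ip{v,\sigma}$. Therefore
$$\|v\|_2^2\le\ip{w,\sigma}+C\eps N\le C\eps^{1/8}N^2.$$
By (\ref{eq:velocity}), $\|\partial_\eps\sigma\|_2\le C\eps^{-15/16}N$. The function $\eps^{-15/16}$ is integrable on $(0,1]$, and $N\le1+a$ at $\eps=1$. So Gr\"onwall's inequality gives $N\le C$. This proves the speed bound and the convergence.

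Finally, $\|H\|_2\le C\|T\|_2\le C\eps$. Lemma \ref{lem:tail} with $\lambda=4a$ and the splitting (\ref{eq:split}) gives $\|g_{4a}(A_j)\|_2\le C\eps^{7/16}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{The general theorem}\label{sec:general}

Each $\alpha_g$ extends to a continuous automorphism of $\rL^0(M,\tau)$.

\begin{thm}\label{thm:general}
Let $\alpha$ be a trace-preserving action of $G$ on a finite von Neumann algebra $(M,\tau)$, and let $c$ be a cocycle satisfying (\ref{eq:hyp}). Then there are an algebraic representation $\rho$ of $G$ in $M$, a unitary cocycle $u$, and $b\in\GL^2(M,\tau)$ with $\ell(b)\le C(G,L)$, such that for all $g,g'\in G$,
$$b^{-1}c_g\alpha_g(b)=\rho(g)u_g,\qquad u_g\alpha_g(\rho(g'))u_g^*=\rho(g').$$
\end{thm}

\begin{proof}
Let $b=b_0e^{\bar\sigma}$, with $b_0$ from \S\ref{sec:reference} and $\bar\sigma$ from Proposition \ref{prop:length}. Then $\ell(b)\le C$. Put $\bar c_g=b^{-1}c_g\alpha_g(b)\in\rL^0(M,\tau)^\times$, and write $c^\eps=(c^0)^{\exp\sigma_\eps}$. Since $e^{\pm\sigma_\eps}\to e^{\pm\bar\sigma}$ in measure, $(c^\eps_g)^{\pm1}\to\bar c_g^{\,\pm1}$ in measure for every $g$. In particular $\bar c_k$ is unitary for $k\in K$.

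\emph{The limit cocycle is smooth.} For positive invertible $x$ we have $\log x=\operatorname{arsinh}\frac{x-x^{-1}}2$. So $\log(c_g^\eps(c_g^\eps)^*)\to\log(\bar c_g\bar c_g^*)$ in measure. By Lemma \ref{lem:geodesic} and $\|H\|_2\to0$, for every $\xi\in\fp$,
$$A_\xi\longrightarrow\bar A_\xi:=\tfrac12\log(\bar c_{\exp\xi}\bar c_{\exp\xi}^*)\quad\text{in measure}.$$
Therefore $\bar A_\xi$ is linear in $\xi$. Proposition \ref{prop:length} gives $g_{4a}(\bar A_j)=0$, so every $\bar A_\xi$ is bounded. If $g=\exp(\xi)k$ is the Cartan decomposition of $g$, then
\begin{equation}\label{eq:polar}
\bar c_g\bar c_g^*=e^{2\bar A_\xi}.
\end{equation}
Thus $\bar c$ is a smooth cocycle with values in $M^\times$, and its derivative is $\bar A$.

From now on $\Theta,D,\nabla,\beta$ refer to $\bar c$. By (\ref{eq:polar}), $\Theta_\xi^21=4\bar A_\xi^2$ for $\xi\in\fp$. This says $\nabla_\xi\bar A_\xi=0$. By symmetry, $\nabla_\xi\bar A_\eta=0$ for all $\xi,\eta\in\fp$. Now (\ref{eq:ricci}) gives
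\begin{equation}\label{eq:triple}
[[\bar A_\xi,\bar A_\eta],\bar A_\zeta]=\bar A_{[[\xi,\eta],\zeta]}\qquad(\xi,\eta,\zeta\in\fp).
\end{equation}

\emph{The algebraic representation.} Define a linear map $\psi:\fg\to M$ by $\psi(\xi)=\bar A_\xi$ and $\psi([\xi,\eta])=[\bar A_\xi,\bar A_\eta]$ for $\xi,\eta\in\fp$. To see that it is well defined, suppose $\sum_k[\xi_k,\eta_k]=0$, and let $z=\sum_k[\bar A_{\xi_k},\bar A_{\eta_k}]$. By (\ref{eq:triple}), $z$ commutes with every $\bar A_\zeta$. Hence
$$\tau(z^2)=\sum_k\tau([z,\bar A_{\xi_k}]\bar A_{\eta_k})=0.$$
As $z$ is skew-adjoint, $z=0$. By (\ref{eq:triple}) and the Jacobi identity, $\psi$ is a Lie algebra homomorphism.

The complexification of $\psi$ is skew-adjoint on the compact form $\fk\oplus\sqrt{-1}\,\fp$. So it integrates to a norm-continuous unitary representation of a compact semisimple group. The Casimir operator is bounded, so only finitely many irreducible types occur. Therefore $\psi(\fg)$ generates a finite dimensional unital $*$-algebra $M_0$, and $\psi$ integrates to an algebraic representation $\rho:G\to M_0^\times$.

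\emph{The unitary part.} For $\xi\in\fp$, the derivation $\nabla_\xi$ vanishes on $M_0$, so $D_\xi=\ad\psi(\xi)$ there. Since $\exp\fp$ generates $G$, it follows that $\beta_g(x)=\rho(g)x\rho(g)^{-1}$ for all $x\in M_0$ and $g\in G$. Put $u_g=\rho(g)^{-1}\bar c_g$. Then $u_g\alpha_g(x)u_g^{-1}=x$ for $x\in M_0$. By (\ref{eq:polar}), $\bar c_g\bar c_g^*=\rho(g)\rho(g)^*$, so $u_g$ is unitary. Finally,
$$u_{gg'}=\rho(g')^{-1}u_g\alpha_g(\rho(g'))\alpha_g(u_{g'})=u_g\alpha_g(u_{g'}).\qedhere$$
\end{proof}

\subsection{Cocycles}\label{sec:cocycles}

\begin{proof}[Proof of Theorem \ref{thm:cocycle}]
Apply Theorem \ref{thm:general} to $\tilde M=\rL^\infty(X,\mu)\bar\otimes M$, with
$$\alpha_g(y)(x)=y(g^{-1}x),\qquad c_g(x)=c(g,g^{-1}x).$$
The measurability in (\ref{eq:hyp}) follows from Fubini's Theorem. The resulting operator $b$ is a measurable field with $\int\ell(b(x))^2\,d\mu(x)=\ell(b)^2$.

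Let $M_0\subset\tilde M$ be the algebra generated by $\rho(G)$. Its inclusion is a measurable field of unital $*$-homomorphisms $\iota_x:M_0\to M$. By the second identity in Theorem \ref{thm:general}, $\iota_{gx}$ is unitarily conjugate to $\iota_x$ for a.e.\ $x$. By ergodicity, the center-valued trace of $\iota_x(e)$ is a.e.\ constant for every minimal projection $e\in M_0$.

Two unital $*$-homomorphisms from $M_0$ into a finite von Neumann algebra are unitarily conjugate if their center-valued traces agree. So a unitary of $\tilde M$ conjugates the field $(\iota_x)_x$ to a constant field. Absorb that unitary into $b$. Then $\rho$ takes values in $1\otimes M$, which $\alpha$ fixes pointwise, so every $u_g$ commutes with $\rho(G)$. Set $u(g,x)=u_g(gx)$ and evaluate the first identity at $gx$.
\end{proof}

\subsection{Lattices}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\pi(\Gamma)$ generates $M$, so that $M$ has separable predual. Word length in $\Gamma$ is at most $C|\gamma|+C$. This is the \v Svarc--Milnor Lemma if $\Gamma$ is cocompact, and the theorem of Lubotzky--Mozes--Raghunathan \cite{LMR} otherwise. Hence $\|\pi(\gamma)\|_\infty\le Ce^{C|\gamma|}$. For large $s$ the series
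$$h(y)=\sum_{\gamma\in\Gamma}e^{-s|y\gamma^{-1}|}\pi(\gamma)^*\pi(\gamma)\qquad(y\in G)$$
converges in norm, locally uniformly. It satisfies
$$h(y)\ge e^{-s|y|},\qquad h(y\gamma)=\pi(\gamma)^*h(y)\pi(\gamma),\qquad h(gy)\le e^{s|g|}h(y).$$
Let $\Phi(y)=h(y)^{1/2}$ on a Borel fundamental domain, and extend it by $\Phi(y\gamma)=\Phi(y)\pi(\gamma)$. Then $\Phi^*\Phi=h$ everywhere. So
$$c(g,y\Gamma)=\Phi(gy)\Phi(y)^{-1}$$
is a cocycle over $G/\Gamma$ with $\|c(g,x)\|_\infty^2\le e^{s|g|}$.

Let $\rho$ and $b(\cdot)$ be given by Theorem \ref{thm:cocycle}, and let $U$ be the unitary group of $\rho(G)'\cap M$. Define
$$W(y)=\rho(y)^{-1}b(y\Gamma)^{-1}\Phi(y)\in\GL^2(M,\tau).$$
Then $W(gy)\in UW(y)$ for every $g$ and a.e.\ $y$. By Fubini's Theorem, a.e.\ $y_0$ has the property that $W(y)\in UW(y_0)$ for a.e.\ $y$. Also $W(y\gamma)=\rho(\gamma)^{-1}W(y)\pi(\gamma)$. Since $U$ commutes with $\rho(G)$, it follows that
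$$W(y_0)\pi(\gamma)W(y_0)^{-1}=\rho(\gamma)u(\gamma)\qquad\text{for some }u(\gamma)\in U.$$
The map $u$ is a homomorphism because it commutes with $\rho$. So $W(y_0)^{-1}$ is the required operator.

For the bound, fix a relatively compact subset of the fundamental domain with positive measure. By Chebyshev's inequality we can choose $y_0$ in it with $\ell(b(y_0\Gamma))\le C$. Clearly $\ell(\Phi(y_0))\le C$. Integrating the identity of Theorem \ref{thm:cocycle} with $g=y_0$, and using subadditivity of $\ell$, gives $\ell(\rho(y_0))\le C$. Hence $\ell(W(y_0))\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Write the algebra generated by $\rho(G)$ as $\bigoplus_i\End(V_i)$, with minimal central projections $p_i$. Then $p_iMp_i=\End(V_i)\otimes M_i$ for a finite von Neumann algebra $M_i$. Moreover $p_iu=1\otimes u^i$ for a unitary representation $u^i$ of $\Gamma$ in $M_i$.

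The group $\Gamma$ embeds as a lattice in the adjoint group of $G$. By \cite{Pe} or \cite[Theorem C]{BH}, every extreme tracial positive definite function on $\Gamma$ is either the Dirac function at the identity or the normalized character of a finite dimensional irreducible unitary representation. By property (T) there are only countably many of the latter \cite{Wa}. So the trace of $u^i$ is a countable convex combination of these functions. Consequently $u^i(\Gamma)''$ is a direct sum of matrix algebras and at most one copy of $L(\Gamma)$, and $u^i$ splits accordingly.
\end{proof}

\subsection{The Lyapunov distribution}

\begin{proof}[Proof of Theorem \ref{thm:lyap}]
Write $\mu_y$ for the spectral measure of $y$. Since $u$ commutes with $\rho$, we have $|\rho(g^m)u(g^m,x)|=|\rho(g)^m|$. For a matrix, the $m$-th roots of the singular values of its $m$-th power converge to the moduli of its eigenvalues. So the spectral measure of $m^{-1}\log|\rho(g)^m|$ converges to $\nu_g$.

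The function $x\mapsto\ell(b(x))$ is integrable, so $\ell(b(g^mx))=o(m)$ for a.e.\ $x$. Hence $\mu_{|b(g^mx)^{\pm1}|}(e^{\delta m},\infty)\to0$ for every $\delta>0$, and the same holds for $b(x)^{\pm1}$. By \cite[Proposition 4.3]{BHL}, all $y,z\in\rL^0(M,\tau)$ satisfy
$$\mu_{|yz|}(st,\infty)\le\mu_{|y|}(s,\infty)+\mu_{|z|}(t,\infty)\qquad(s,t>0).$$
Apply this to the formula for $c(g^m,x)$ in Theorem \ref{thm:cocycle}, and to the same formula solved for $\rho(g^m)u(g^m,x)$. It follows that $\mu_{|c(g^m,x)|}(e^{tm},\infty)\to\nu_g(t,\infty)$ whenever $t$ is not an atom of $\nu_g$.
\end{proof}

\subsection{Almost representations}

\begin{proof}[Proof of Theorem \ref{thm:almost}]
Let $C-1$ be the bound on $\ell(b)$ from Theorem \ref{thm:main}. Suppose the statement fails for some $\delta$. Take counterexamples $\pi_k$, of dimensions $d_k$, with $\delta'=1/k$. They define a homomorphism $\pi:\Gamma\to M^\times$, where $M$ is a tracial ultraproduct of the algebras $\mathrm M_{d_k}(\C)$. Let $b,\rho,u$ be given by Theorem \ref{thm:main}. By polar decomposition we may assume $b=e^\sigma$ with $\sigma$ self-adjoint.

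As $r\to\infty$, the operators
$$e^{-f_r(\sigma)}\pi(s)e^{f_r(\sigma)}-\rho(s)u(s)\qquad(s\in\Sigma)$$
tend to $0$ in measure. Fix $r$ so that the spectral measures of their absolute values give mass less than $\delta/2$ to $[\delta/2,\infty)$. Lift $f_r(\sigma)$ to a bounded self-adjoint sequence $(\sigma_k)$, and put $b_k=e^{\sigma_k}$.

Matrix units lift from a tracial ultraproduct. So the finite dimensional algebra generated by $\rho(G)$ lifts to $*$-homomorphisms into $\mathrm M_{d_k}(\C)$, which may be non-unital. Using the trivial representation on the complementary corner, we obtain algebraic representations $\rho_k$ that lift $\rho$. Lift each $u(s)$ to a bounded sequence, average it over the unitary group of the algebra generated by $\rho_k(G)$, and take a unitary polar part in the commutant. This gives unitary lifts $u_k(s)$ commuting with $\rho_k(G)$.

Spectral measures of bounded self-adjoint sequences converge along the ultrafilter. So $(b_k,\rho_k,u_k)$ satisfies the conclusion for some $k$, a contradiction.
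\end{proof}

\appendix
\section{Glossary}\label{sec:glossary}

\begin{itemize}
\item $\ell(b)=\|\log|b|\|_2$, and $\GL^2(M,\tau)=\{b\in\rL^0(M,\tau)^\times:\ell(b)<\infty\}$.
\item $c^b_g=b^{-1}c_g\alpha_g(b)$.
\item $\theta_g(x)=c_g\alpha_g(x)c_g^*$ and $\beta_g(x)=c_g\alpha_g(x)c_g^{-1}$, with derivatives $\Theta$ and $D$.
\item $\cA$ is the algebra of smooth elements, and $\cA_K$ is its self-adjoint $K$-fixed part.
\item $A_\xi=\frac12\Theta_\xi1$ and $\nabla_\xi=D_\xi-\ad A_\xi$.
\item $H_{ij}=\nabla_iA_j$, $F_{ij}=[A_i,A_j]$ and $T=\sum_iH_{ii}$.
\item $\sL=\sum_i\big(-\nabla_i^2+(\ad A_i)^2\big)$ and $\Delta=\sum_i\Theta_i^2$.
\item $\sQ_s=(\ad s)\coth(\ad s)$ and $\sS_s=(\ad s)/\sinh(\ad s)$.
\item $f_\lambda$ is truncation at height $\lambda$, $g_\lambda(t)=t-f_\lambda(t)$, and $E_\lambda^2=\sum_{i,j}\|[A_i,g_\lambda(A_j)]\|_2^2$.
\end{itemize}

\end{document}
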